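\documentclass[10pt,a4paper]{article}

\usepackage{amsmath, amsthm, amssymb, amsfonts}
\usepackage[T1]{fontenc}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\pr}{\mathsf{p}}
\newcommand{\Hn}{\mathcal{H}^n}
\newcommand{\RCD}{\mathsf{RCD}}
\newcommand{\nc}{\mathsf{ncRCD}}
\newcommand{\Con}{\mathsf{Con}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Noncollapsed Spaces with Lower Ricci Bounds are Manifolds outside Topological Codimension Three}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A noncollapsed $\RCD(K,n)$ space without boundary, and in particular a noncollapsed Ricci limit space, is shown to be a topological manifold outside a closed set of covering dimension at most $n-3$. This bound is optimal for $\RCD$ spaces. We also show that outside a set of covering dimension at most $k$, \emph{every} tangent cone splits off $\R^{k+1}$. For Ricci limit spaces it follows that the points with non-homeomorphic tangent cones form a set of covering dimension at most $n-5$. The last two statements are conjectures of Naber and of Colding and Naber, with covering dimension in place of Hausdorff dimension.
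\end{abstract}

\section{Introduction}

The curvature-dimension condition of Sturm \cite{St} and Lott \& Villani \cite{LV} admits spaces which are not manifolds. By a theorem of Bacher and Sturm \cite{BS}, the Euclidean cone over a closed $(n-1)$-manifold with $\mathsf{Ric}\ge n-2$ satisfies $\mathsf{CD}(0,n)$, whatever the topology of that manifold. Ketterer \cite{Ke} extended this to the Riemannian condition $\RCD$ and to singular cross sections.

Such cones are the infinitesimal models of noncollapsed Ricci limit spaces \cite{CC} and of noncollapsed $\RCD$ spaces \cite{DG2}. They do not determine the local topology, however. A point may fail to be a manifold point although all its tangent cones are homeomorphic to $\R^n$ \cite{Me}. The tangent cones at one point may have different Euclidean factors, and even different topological types \cite{CN}.

We ask how large the sets are on which these phenomena occur, and we measure them by their covering dimension, denoted by $\dim$.

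\subsection{Statement of the Main Results}

\begin{theorem}\label{main1}
Let $X$ be a noncollapsed $\RCD(K,n)$ space without boundary, $n\ge3$. Then $X$ is a topological $n$-manifold outside a closed set of covering dimension at most $n-3$.

Moreover, the singular set of $X$ is the union of a set of covering dimension at most $n-3$ and of countably many locally flat $(n-2)$-dimensional submanifolds of the manifold part.
\end{theorem}

The bound is attained by $\R^{n-3}\times\Con(\R P^2)$. For Alexandrov spaces the first assertion follows from Perelman's theorem on conical neighborhoods, which has no analogue under Ricci bounds.

Cheeger and Colding \cite{CC} proved that a noncollapsed Ricci limit space is a manifold outside a closed set of dimension at most $n-2$. Kapovitch and Mondino \cite{KM} extended this to $\RCD$ spaces. Cheeger, Jiang and Naber \cite{CJN} showed that for limit spaces the exceptional set can be chosen rectifiable, with locally finite $\mathcal H^{n-2}$-measure. Much more is known for $n=3$ and for limits which split off $\R^{n-3}$ \cite{ST,BPS}. For general spaces with $n\ge4$ we know of no earlier improvement of the bound $n-2$, in either Hausdorff or covering dimension; see the introduction of \cite{BPS}. Cheeger and Colding conjectured that limit spaces are manifolds outside Hausdorff codimension four \cite[Conjecture 0.7]{CC}. Theorem \ref{main1} does not prove that statement: it gives codimension three, and covering dimension can be smaller than Hausdorff dimension.

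\bigskip

Our second result concerns tangent cones. The classical stratum $\mathcal S_k$ consists of the points at which \emph{no} tangent cone splits off $\R^{k+1}$. It has Hausdorff dimension at most $k$ \cite{CC,DG2}. We consider the larger set
$$\widehat{\mathcal S}_k:=\{x\in X:\ \text{\emph{some} tangent cone at $x$ does not split off }\R^{k+1}\}.$$

\begin{theorem}\label{main2}
In every noncollapsed $\RCD(K,n)$ space, $\dim\widehat{\mathcal S}_k\le k$ for $0\le k\le n-1$.
\end{theorem}

Products of $\R^k$ with cones show that this is optimal. Naber \cite[Conjecture 2.16]{Na} conjectured such a bound for the Hausdorff dimension, and counterexamples to that version have recently been given \cite{Mix}. Colding and Naber \cite[Conjecture 1.2]{CN} conjectured that the points of a noncollapsed limit space with non-homeomorphic tangent cones have Hausdorff dimension at most $n-5$. Bru\`e, Pigati and Semola \cite{BPS} proved this for $n=4$ and observed that the general case would follow from Naber's conjecture. Through their work, Theorem \ref{main2} yields the sharp bound $n-5$ for the covering dimension, for all $n$ (Corollary \ref{cor}).

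\bigskip

The proof of Theorem \ref{main1} rests on an alternative. The singular set is a countable union of closed sets $F$ along which the volume ratio is almost constant. At small scales, a harmonic map sends $F$ almost isometrically into $\R^{n-2}$. If the image contains a ball of definite size, we show that the space is a manifold near the corresponding point. Otherwise the image has holes everywhere. These may be arbitrarily small, as in the Cantor-type singular sets of Li and Naber \cite{LN}, so they are useless for estimating measure. They do suffice to lower the covering dimension. The proof of Theorem \ref{main2} applies the same perturbation lemma (Lemma \ref{avoid}) along a sparse sequence of scales.

\subsection{Basic Definitions and Notations}

An $\RCD(K,n)$ space is a $\mathsf{CD}(K,n)$ space whose Sobolev space $W^{1,2}$ is a Hilbert space. It is \textit{noncollapsed}, in short $\nc(K,n)$, if its reference measure is $\Hn$. A \textit{noncollapsed Ricci limit space} is a pointed Gromov--Hausdorff limit of complete Riemannian $n$-manifolds with uniform lower bounds on the Ricci curvature and on the volume of the unit ball at the base point. We write $B_r(x)$ and $\bar B_r(x)$ for open and closed balls, and
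$$\Theta(x,r):=\frac{\Hn(B_r(x))}{\omega_nr^n},\qquad \Theta(x):=\lim_{r\to0}\Theta(x,r)\in(0,1]$$
for the \textit{volume ratio} and the \textit{density}.

$\Con(Z)$ denotes the Euclidean cone over $Z$. A \textit{tangent cone} at $x$ is a pointed limit of spaces $(X,\dd/r_i,x)$ with $r_i\to0$. The \textit{singular set} is $\{\Theta<1\}$; at all other points the only tangent cone is $\R^n$. The space has \textit{no boundary} if no tangent cone is a half-space. Noncollapsed Ricci limit spaces are $\nc$ spaces without boundary \cite{CC}. A \textit{manifold point} is a point with a neighborhood homeomorphic to $\R^n$. The manifold points form an open set.

A subset of a metric space is \textit{$t$-separated} if distinct points of it have distance at least $t$. The space is \textit{$D$-doubling} if, for all $r$, an $r/2$-separated subset of a ball of radius $r$ has at most $D$ points. By the Bishop--Gromov inequality, subsets of closed unit balls in $\nc(-1,n)$ spaces are $D(n)$-doubling. The \textit{distortion} of a map $u$ is $\sup_{x,y}|\dd(u(x),u(y))-\dd(x,y)|$. The empty set has dimension $-1$.

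\subsection{Some Technical Ingredients}

The following four lemmas are known. The first is contained in \cite[Theorems III 1, III 2, VI 2]{HW}.

\begin{lemma}[Covering dimension]\label{dim}
Let $A$ be a separable metric space.
\begin{itemize}
\item[(i)] If $A$ is a countable union of closed subsets of dimension at most $k$, then every subset of $A$ has dimension at most $k$.
\item[(ii)] If every bounded continuous map $A\to\R^{k+1}$ is a uniform limit of continuous maps without zeros, then $\dim A\le k$.
\end{itemize}
\end{lemma}

For limit spaces the next lemma goes back to \cite{CC}. In general, (i) is taken from \cite{DG2}, (ii) from \cite{DG2,KM} and (iii) from \cite[Theorem 1.6]{BNS}. Part (iv) combines \cite{DG1} with the splitting theorem and is the cone splitting principle of \cite{ChN1}.

\begin{lemma}[Convergence and cones]\label{geo}
Let $(X_i,x_i)$ be $\nc(K_i,n)$ spaces with $K_i\to0$. A subsequence has a pointed Gromov--Hausdorff limit $(Y,o)$, and $\Hn(B_1(x_i))\to\Hn(B_1(o))$. Assume that the latter number is positive.
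\begin{itemize}
\item[(i)] $Y$ is $\nc(0,n)$ and the measures converge. If $y_i\to y$, then $\Theta(y_i,r)\to\Theta(y,r)$ for all $r>0$, and $\Theta(y)\le\liminf\Theta(y_i)$.
\item[(ii)] If $\Theta(o,2)=1$, then $B_1(o)$ is a Euclidean ball. There is $\eps_n>0$ such that in any $\nc(K,n)$ space all points with $\Theta>1-\eps_n$ are manifold points.
\item[(iii)] If the $X_i$ have no boundary, then $Y$ has no boundary.
\item[(iv)] If $\Theta(o,\cdot)$ is constant, as it is for tangent cones, then $Y$ is a Euclidean cone with vertex $o$. The set of all its vertices is $\{\Theta\le\Theta(o)\}$. There is a splitting $Y=\R^l\times\Con(Z)$ in which this set is the product of $\R^l$ with the origin of $\Con(Z)$.
\end{itemize}
\end{lemma}

For the analytic facts we refer to \cite{Ji}, \cite[Lemma 3.1]{MN} and \cite[Section 4]{AH}.

\begin{lemma}[Harmonic functions]\label{ana}
\begin{itemize}
\item[(i)] Let $X$ be $\nc(-1,n)$ and $r\le1$. A bounded function $f$ with bounded Laplacian on $B_{2r}(x)$ is locally Lipschitz, and $|\nabla f|\le C(n)(r^{-1}\sup|f|+r\sup|\Delta f|)$ on $B_r(x)$. There is a function $0\le\chi\le1$, supported in $B_{2r}(x)$ and equal to $1$ on $B_r(x)$, with $r|\nabla\chi|+r^2|\Delta\chi|\le C(n)$.
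\item[(ii)] In the situation of Lemma \ref{geo}, uniformly bounded functions $f_i$ on $B_R(x_i)$ with $\sup|\Delta f_i|\to0$ subconverge locally uniformly to a harmonic function on $B_R(o)$. Conversely, if $R'<R$, every harmonic function on $B_R(o)$ is, along a subsequence, a uniform limit of harmonic functions on $B_{R'}(x_i)$.
\end{itemize}
\end{lemma}

Finally we need a special case of the fact that proper topological submersions are bundles \cite[\S6]{Si}.

\begin{lemma}[Siebenmann]\label{sieb}
Let $\Pi$ be a proper continuous map from a topological $n$-manifold to an open convex subset of $\R^{n-1}$. Suppose that near each point there is a function $a$ such that $(\Pi,a)$ is a homeomorphism onto an open subset of $\R^n$. Then $\Pi$ is a trivial bundle whose fiber is a closed $1$-manifold.
\end{lemma}

\section{Manifold Structure in Codimension Two}

\subsection{Metric Spaces with Holes}

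\begin{definition}[Thin set]
A subset $P$ of a metric space is $(k,C,\sigma)$-thin at scale $r$ if, for all $t\in[\sigma,1]$, every $tr$-separated subset of $P$ which lies in a ball of radius $r$ has at most $Ct^{-k}$ points.
\end{definition}

The zeros of a map into $\R^{k+1}$ can be pushed off a thin set. This is a one-scale form of Szpilrajn's argument comparing dimension and measure \cite[Chapter VII]{HW}; see \cite{LLNR} for related estimates of the Urysohn width.

\begin{lemma}\label{avoid}
For $k\ge0$ and $C,D\ge1$ there is $\sigma=\sigma(k,C,D)\in(0,1)$ with the following property. Let $A$ be $D$-doubling, let $P\subset A$ be $(k,C,\sigma)$-thin at scale $r$, and let $f:P\to\R^{k+1}$ be $L$-Lipschitz. Then there is an $L$-Lipschitz map $h:A\to\R^{k+1}$ with
$$|h|\le Lr\ \text{ on }A,\qquad |f+h|\ge\sigma Lr\ \text{ on }P.$$
\end{lemma}

\begin{proof}
We may assume $r=L=1$. Take a maximal $1$-separated subset of $A$, so that the unit balls around its points cover $A$. Divide it into $J=J(D)$ classes, each of which is $6$-separated. Put $s_0=1$, choose $s_1,\dots,s_J>0$ with
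$$3^{k+1}Cs_j<(s_{j-1}/2)^{k+1},$$
and let $\sigma:=s_J$. Note that $s_j<s_{j-1}/2$.

Starting from $h_0=0$, we construct maps $h_j$ such that $h_j-h_{j-1}$ has supremum and Lipschitz constant at most $s_{j-1}/2$, and such that $|f+h_j|\ge s_j$ on $P\cap B_1(x)$ for all $x$ in the first $j$ classes. Since $\sum_j s_{j-1}/2\le1$, the map $h=h_J$ is then as required.

Suppose that $h_{j-1}$ is given, and let $x$ belong to the $j$-th class. The map $f+h_{j-1}$ is $2$-Lipschitz. Hence the $s_j$-neighborhood of $(f+h_{j-1})(P\cap B_1(x))$ is covered by at most $Cs_j^{-k}$ balls of radius $3s_j$. Comparing volumes, we find $w_x\in\R^{k+1}$ outside this neighborhood with $|w_x|\le s_{j-1}/2$. Put
$$h_j:=h_{j-1}-\sum_x\min\{1,(2-\dd(x,\cdot))_+\}\,w_x,$$
the sum being taken over the $j$-th class. The supports of the summands have mutual distance at least $2$, which gives the bounds on $h_j-h_{j-1}$. On the new balls $|f+h_j|\ge s_j$ by the choice of $w_x$. On the earlier ones $|f+h_j|\ge s_{j-1}/2\ge s_j$.
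\end{proof}

\begin{theorem}\label{holes}
For $m,D\ge1$ there is $\eps=\eps(m,D)\in(0,1)$ with the following property. Let $A$ be a compact $D$-doubling space. Suppose that for all $x\in A$ and $r\le1$ there is a continuous map $u:\bar B_r(x)\to\R^m$ of distortion at most $\eps r$ whose image contains no open ball of radius $\eps r$. Then $\dim A\le m-1$.
\end{theorem}

\begin{proof}
Lipschitz maps are dense among the continuous ones. By Lemma \ref{dim} it therefore suffices to find, for each $1$-Lipschitz $f:A\to\R^m$ and each $r\le1$, a continuous map without zeros within distance $2r$ of $f$.

Let $\{x_1,\dots,x_N\}$ be a maximal $r$-separated set, let $u_i$ be the given map on $\bar B_r(x_i)$, and let $P$ be the union of the spheres $\{\dd(x_i,\cdot)=r\}$. If $2\eps\le t\le1$, then $u_i$ maps a $tr$-separated subset of the $i$-th sphere to a $tr/2$-separated set within distance $tr/2$ of a round sphere of radius $r$. Such a set has at most $C(m)t^{1-m}$ points. A ball of radius $r$ meets at most $C(D)$ of the spheres. Thus there is $C=C(m,D)$ such that $P$ is $(m-1,C,\sigma)$-thin at scale $r$ whenever $\sigma\ge2\eps$. We fix
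$$\sigma:=\sigma(m-1,C,D),\qquad \eps:=\sigma/(30m).$$
Lemma \ref{avoid} gives a $2$-Lipschitz map $g:A\to\R^m$ with $|g-f|\le r$ on $A$ and $|g|\ge\sigma r$ on $P$.

Next we remove the zeros of $g$ on a single ball $\bar B_r(x_i)$. Define $G:\R^m\to\R^m$ by its components
$$G^a(w):=\inf\{g^a(y)+2|w-u_i(y)|:\ y\in\bar B_r(x_i)\}.$$
This map is $2\sqrt m$-Lipschitz, and $|G\circ u_i-g|\le2\sqrt m\,\eps r$. Divide $\R^m$ into cubes of side $2\eps r$. Each open cube contains a point outside the image of $u_i$. Radial projection from these points, as in \cite{FF}, turns $u_i$ into a continuous map $u_i'$ into the $(m-1)$-skeleton with $|u_i'-u_i|\le2\sqrt m\,\eps r$. The image of the skeleton under $G$ is a null set. Choose $w$ outside it with $|w|\le\eps r$. Then $g_i:=G\circ u_i'-w$ has no zeros, and
$$|g_i-g|\le7m\eps r<\sigma r/4\qquad\text{on }\bar B_r(x_i).$$

The open sets $W_i:=B_r(x_i)\setminus\bigcup_{l<i}\bar B_r(x_l)$ are disjoint and cover $A\setminus P$. Let $\xi:[0,\infty)\to[0,1]$ be continuous, equal to $1$ on $[0,\sigma r/4]$ and to $0$ on $[\sigma r/2,\infty)$. Put
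$$g':=g+\xi(|g|)(g_i-g)\ \text{ on }W_i,\qquad g':=g\ \text{ elsewhere}.$$
This map is continuous, because it agrees with $g$ near $P$. Where $|g|\le\sigma r/4$ it equals one of the $g_i$. Everywhere else $|g'-g|<|g|$. So $g'$ has no zeros, and $|g'-f|\le2r$.
\end{proof}

\subsection{Harmonic Maps on Almost Conical Balls}

For the rest of this section we fix $n\ge3$ and put $m:=n-2$. For $0<\theta<1$ let $Y_\theta$ be the product of $\R^m$ with the cone over a circle of length $2\pi\theta$. Its metric is
$$|dw|^2+d\rho^2+\theta^2\rho^2d\varphi^2,\qquad w\in\R^m,\quad\rho\ge0,\quad\varphi\in\R/2\pi\mathbb Z.$$
We call $\{\rho=0\}$ the \textit{edge} and identify it with $\R^m$. A \textit{model} is either $Y_\theta$ with the projection $\pr:Y_\theta\to\R^m$, or $\R^n$ with $\pr=\mathrm{id}$. In both cases $o$ denotes the origin and $\R^q$ the target of $\pr$.

\begin{lemma}\label{decay}
For each model there are $\Lambda\ge1$ and $\alpha>0$ as follows. If $v:B_1(o)\to\R^q$ is harmonic, $|v|\le1$ and $v(o)=0$, then there is a matrix $M$ with $\|M\|\le\Lambda$ and $|v-M\pr|\le\Lambda\,\dd(o,\cdot)^{1+\alpha}$.
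\end{lemma}

\begin{proof}
For $\R^n$ this is classical. On $Y_\theta$, difference quotients of $v$ in the variable $w$ are harmonic. By Lemma \ref{ana}(i), the first and second $w$-derivatives of $v$ are therefore bounded and Lipschitz on $B_{1/2}(o)$, with uniform constants. Taylor's formula with $M:=\partial_wv(o)$ gives
$$|v(w,\rho,\varphi)-v(0,\rho,\varphi)-Mw|\le C(|w|^2+\rho|w|).$$
The function $v_0:=v(0,\cdot,\cdot)$ has bounded Laplacian on the punctured two-dimensional cone. In the conformal coordinate $\zeta=\rho^{1/\theta}e^{i\varphi}$ its Euclidean Laplacian is $O(|\zeta|^{2\theta-2})$, which is in $L^s$ for $s<1/(1-\theta)$. The puncture is removable since $v_0$ is bounded. By elliptic regularity, $|v_0|\le C_\gamma|\zeta|^\gamma=C_\gamma\rho^{\gamma/\theta}$ near $0$ for every $\gamma<\min\{1,2\theta\}$. We choose $\gamma>\theta$ and put $\alpha:=\gamma/\theta-1$.
\end{proof}

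\begin{definition}[Almost linear map]
Fix a model. An $\eta$-approximation at $(x,r)$ is a map $\psi:B_r(x)\to B_r(o)$ with $\psi(x)=o$, distortion at most $\eta r$ and $\eta r$-dense image. A map $u:B_r(x)\to\R^q$ is $(\eps,\eta)$-linear at $(x,r)$ with matrix $T\in GL(q)$ if, for some such $\psi$,
$$|T(u-u(x))-\pr\circ\psi|\le\eps r\qquad\text{on }B_r(x).$$
\end{definition}

The next two lemmas are variants of the transformation theorem and of the canonical Reifenberg theorem \cite{ChN2,CJN}; see \cite{BNS,HP} for $\RCD$ versions. We prove them in the form we need.

\begin{lemma}\label{step}
For each model there are $\lambda\in(0,\frac12)$ and $\eps_0\in(0,\lambda/6]$ such that the following holds for all $\eps\le\eps_0$ and $\eta\le\eta_0(\eps)$, where $0<\eta_0(\eps)\le\eps$. Let $X$ be $\nc(-\eta,n)$ and $r\le1$. Let $u$ be $(\eps,\eta)$-linear at $(x,r)$ with matrix $T$, and let $r|\Delta(Tu)|\le\eta$. If there is an $\eta$-approximation at $(x,\lambda r)$, then $u$ is $(\eps,\eta)$-linear at $(x,\lambda r)$ with a matrix $ST$ such that $\|S\|,\|S^{-1}\|\le2$.
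\end{lemma}

\begin{proof}
Choose $\lambda$ and $\eps_0$ so that also $4\Lambda\lambda^\alpha\le1$ and $\Lambda\eps_0\le\frac12$. We may assume $r=1$, $T=I$ and $u(x)=0$. Suppose that for some $\eps$ there are counterexamples $u_i$ with $\eta_i\to0$. Let $\psi_i$ and $\psi_i'$ be the approximations at the scales $1$ and $\lambda$.

Along a subsequence, the $\psi_i$ identify the limit of the unit balls with $B_1(o)$. The $u_i$ converge locally uniformly to a harmonic map $v$ with $v(o)=0$ and $|v-\pr|\le\eps$. The $\psi_i'$ converge to an isometry $\iota$ of $\bar B_\lambda(o)$ fixing $o$. We have $\pr\circ\iota=O\pr$ with an orthogonal matrix $O$. For $Y_\theta$ this holds because $\iota$ preserves the edge and $\pr$ is the nearest point projection to it.

Lemma \ref{decay}, applied to $(v-\pr)/\eps$, gives a matrix $M$ with $\|M\|\le\frac12$ and $|v-(I+M)\pr|\le\eps\lambda/4$ on $\bar B_\lambda(o)$. For $S:=O(I+M)^{-1}$ we get $\|S\|,\|S^{-1}\|\le2$ and $|Sv-\pr\circ\iota|\le\eps\lambda/2$. Hence $|Su_i-\pr\circ\psi_i'|\le\eps\lambda$ for large $i$, a contradiction.
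\end{proof}

\begin{lemma}\label{chart}
Let $\nc(K_i,n)$ spaces $(X_i,z_i)$ with $K_i\to0$ converge to a space $(Y,z)$ which is a flat $n$-manifold near $z$. Let $\Phi_i:B_R(z_i)\to\R^n$ satisfy $|\Delta\Phi_i|\le C$ and converge uniformly to a map $\Phi$ which is smooth near $z$ and whose differential at $z$ is an isometry. Then for large $i$, $\Phi_i$ maps a neighborhood of $z_i$ homeomorphically onto an open subset of $\R^n$.
\end{lemma}

\begin{proof}
Take $\lambda$, $\eps=\eps_0$ and $\eta=\eta_0(\eps)$ for the model $\R^n$. Choose $s\le\min\{1,R/4,\eta/C\}$ so small that $B_{4s}(z)$ is a Euclidean ball on which $\|d\Phi-d\Phi(z)\|\le\eps/2$. For large $i$ and all $y\in B_{s/2}(z_i)$, the map $\Phi_i$ is $(\eps,\eta)$-linear at $(y,s)$ with matrix $I$.

By volume convergence and the Bishop--Gromov inequality, $\Theta(y,r)\to1$ uniformly in such $y$ and in $r\le2s$. By Lemma \ref{geo}(ii), for large $i$ every such $y$ is a manifold point and has $\eta$-approximations at all scales $r\le s$. So Lemma \ref{step} can be iterated, and $\Phi_i$ is $(\eps,\eta)$-linear at $(y,\lambda^js)$ with a matrix $T_j$ of norm at most $2^j$. The condition on the Laplacian persists because $(2\lambda)^jsC\le\eta$.

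If $\lambda^{j+1}s\le\dd(y,y')<\lambda^js$, we obtain
$$|T_j(\Phi_i(y')-\Phi_i(y))|\ge(\lambda-\eta-\eps)\lambda^js>0.$$
Thus $\Phi_i$ is injective on $B_{s/2}(z_i)$. Invariance of domain concludes the proof.
\end{proof}

\subsection{Edges without Holes}

\begin{definition}[Pinched set]
A closed set $F\subset X$ is $(\theta,\delta)$-pinched if $X$ is an $\nc(-\delta,n)$ space without boundary and $|\Theta(x,r)-\theta|\le\delta$ for all $x\in F$ and $r\le1/\delta$. A point of $F$ is a flat point of $F$ if it has an open neighborhood $Q$ such that $(Q,Q\cap F)$ is homeomorphic to $(\R^n,\R^{n-2})$.
\end{definition}

Pinching is preserved when the metric is multiplied by a factor larger than one. Let $0<\theta<1$, let $F_i\subset X_i$ be $(\theta,\delta_i)$-pinched with $\delta_i\to0$, and let $y_i\in F_i$ and $r_i\le1$. Lemma \ref{geo} gives:
\begin{itemize}
\item[$(\ast)$] Every subsequential limit of $(X_i,\dd/r_i,y_i)$ is a cone of density $\theta$, and all limits of points of $F_i$ are vertices. The vertices form a Euclidean space of dimension $l\le m$. If $l=m$, the cone is $Y_\theta$.
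\end{itemize}
Indeed, a cone with $l\ge n-1$ is $\R^n$ or a half-space. A cone with $l=m$ is the product of $\R^m$ with a cone over a circle or over an interval. Here $\R^n$ is excluded by $\theta<1$, and half-spaces and intervals by the absence of boundary.

\begin{theorem}\label{edge}
Let $0<\theta<1$, let $F_i\subset X_i$ be $(\theta,\delta_i)$-pinched with $\delta_i\to0$, and let $x_i\in F_i$ with $(X_i,x_i)\to(Y_\theta,o)$. Let $u_i:B_4(x_i)\to\R^m$ be harmonic maps with $u_i(x_i)=0$ which converge uniformly to $\pr$. Assume that
\begin{equation}\label{full}
u_i(F_i\cap B_4(x_i))\supset B_2(0).
\end{equation}
Then $x_i$ is a flat point of $F_i$ for all large $i$.
\end{theorem}

We will slice the space by $u_i$ and by a regularized distance from $F_i$. Slices of a similar kind, at generic levels, are used in \cite{BPS}. Under assumption (\ref{full}) we are able to control all levels.

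\begin{proof}
We establish three lemmas and then assemble the homeomorphism. Write $\rho_i:=\dd(\cdot,F_i)$. By $(\ast)$, the distortion of $u_i$ on $F_i\cap B_4(x_i)$ tends to zero.

\begin{lemma}\label{blow}
For large $i$ the map $u_i$ is injective on $F_i\cap B_{1/2}(x_i)$. Moreover, for arbitrary $y_i\in F_i\cap B_1(x_i)$ and $r_i\to0$ there are $T_i\in GL(m)$ such that
$$(X_i,\dd/r_i,y_i)\to(Y_\theta,o),\qquad T_i(u_i-u_i(y_i))/r_i\to\pr,\qquad\rho_i/r_i\to\rho,$$
where the functions converge locally uniformly.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{blow}]
We use the model $Y_\theta$. Fix $\eps\le\eps_0$ so small that $m+1$ points of a Euclidean space are affinely independent whenever their distances differ by at most $5\eps$ from those of $0,e_1/5,\dots,e_m/5$. If $\eta\le\eta_0(\eps)$ is small enough and $i$ is large, then every $\eta$-approximation $\psi$ at $(y,r)$, with $y\in F_i$ and $r\le1$, satisfies
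\begin{equation}\label{near}
\rho(\psi(y'))\le\eps r\qquad\text{for all }y'\in F_i\cap B_r(y).
\end{equation}
This follows from $(\ast)$ by compactness. Indeed, as $\eta\to0$ and $i\to\infty$, the rescaled maps $\psi$ subconverge to a pointed isometry between the closed unit balls of two cones. It extends radially to the cones and therefore maps vertices to vertices. We fix such an $\eta$.

We claim that for large $i$, all $y\in F_i\cap B_1(x_i)$ and all $j\ge0$, the map $u_i$ is $(\eps,\eta)$-linear at $(y,\lambda^j)$ with an approximation $\psi_j$ and a matrix $M_j$, where
$$M_0=I,\qquad\|M_jM_{j-1}^{-1}\|\le2,\qquad\|M_{j-1}M_j^{-1}\|\le2.$$
For $j=0$ this follows from $u_i\to\pr$ and the invariance of $Y_\theta$ under translations along the edge. Suppose that it holds at $y$ up to the index $j$.

Let $y'\in F_i$ with $\lambda^{l+1}\le\dd(y,y')<\lambda^l$ for some $0\le l\le j$. By (\ref{near}),
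\begin{equation}\label{lower}
|M_l(u_i(y')-u_i(y))|\ge(\lambda-3\eps)\lambda^l\ge\tfrac12\lambda^{l+1}.
\end{equation}
If $l<j$, this gives $|M_j(u_i(y')-u_i(y))|\ge2^{l-j-1}\lambda^{l+1}\ge\lambda^j/4$. Consequently,
\begin{equation}\label{local}
y'\in F_i\cap B_1(y),\quad|M_j(u_i(y')-u_i(y))|<\lambda^j/4\quad\Longrightarrow\quad\dd(y,y')<\lambda^j.
\end{equation}
Now let $w\in\R^m$ with $|w|<\lambda^j/4$. Then $|M_j^{-1}w|\le\frac14$. By (\ref{full}) there is $y'\in F_i\cap B_4(x_i)$ with $u_i(y')=u_i(y)+M_j^{-1}w$. It lies in $B_1(y)$, since $u_i$ has small distortion on $F_i$. From (\ref{local}), (\ref{near}) and almost linearity we conclude that
\begin{equation}\label{dense}
\dd\bigl(w,\psi_j(F_i\cap B_{\lambda^j}(y))\bigr)\le2\eps\lambda^j\qquad\text{for all points $w$ of the edge with }|w|<\lambda^j/4.
\end{equation}

It follows that there is an $\eta$-approximation at $(y,\lambda^{j+1})$, as soon as $i$ exceeds a bound independent of $y$ and $j$. Otherwise we take counterexamples with $i\to\infty$, rescale them by $\lambda^{-j}$ and pass to a limit. By (\ref{dense}) and the choice of $\eps$, the limit cone has $m+1$ affinely independent vertices. By $(\ast)$ it is $Y_\theta$, so the approximations do exist for large $i$. Lemma \ref{step} now completes the induction.

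Injectivity follows from (\ref{lower}). For the second assertion choose $\eps_i\to0$ and corresponding $\eta_i$ so slowly that the claim, (\ref{near}) and (\ref{dense}) hold in $X_i$ with these parameters. Then choose $j_i\ge0$ with $\lambda^{j_i}/r_i\to\infty$ and $\eps_i\lambda^{j_i}/r_i\to0$. The approximations and matrices at $(y_i,\lambda^{j_i})$ give the first two convergences. By (\ref{near}) and (\ref{dense}), the sets $F_i$ converge to the whole edge, which gives the third.
\end{proof}

Put $\tau_i:=1/i$ and
$$\Omega_i:=\{z\in B_{1/2}(x_i):0<\rho_i(z)<4\tau_i\},\qquad U_i:=\{z\in B_{1/4}(x_i):\rho_i(z)<2\tau_i\}.$$
Given $z_i\in\Omega_i$, we can apply Lemma \ref{blow} with $r_i=\rho_i(z_i)$ and with a point $y_i\in F_i$ nearest to $z_i$. Along a subsequence, $z_i$ converges to a point $z\in Y_\theta$ with $\rho(z)=1$. We call this the \textit{blow-up at $z_i$}.

\begin{lemma}\label{reg}
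For large $i$ there are locally Lipschitz functions $b_i$ on $\Omega_i$ with $\sup|b_i/\rho_i-1|\to0$ and $\rho_i|\Delta b_i|\le C(n)$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{reg}]
There are $\gamma_i\to0$ such that for every $z\in\Omega_i$ some harmonic function $h_z$ on $B_{\rho_i(z)/2}(z)$ satisfies $|h_z-\log\rho_i|\le\gamma_i$. To see this, blow up at a sequence of presumed counterexamples and apply Lemma \ref{ana}(ii) to $\log\rho$, which is harmonic off the edge. The gradient estimate for $h_z-\log\rho_i(z)$ gives $\rho_i|\nabla h_z|\le C$ on $B_{\rho_i(z)/4}(z)$.

Choose a maximal family of points $z_a\in\Omega_i$ for which the balls $B_{\rho_i(z_a)/50}(z_a)$ are disjoint. The balls $B_{\rho_i(z_a)/10}(z_a)$ cover $\Omega_i$, and their doubles are locally finite in $\Omega_i$ and have bounded overlap. Lemma \ref{ana}(i) provides a partition of unity $(\chi_a)$ on $\Omega_i$, subordinate to the doubled balls, with $\rho_i|\nabla\chi_a|+\rho_i^2|\Delta\chi_a|\le C$. Let $h:=\sum_a\chi_ah_{z_a}$. Then $|h-\log\rho_i|\le\gamma_i$. Since $\sum_a\nabla\chi_a=0$ and $\sum_a\Delta\chi_a=0$, we also have $\rho_i|\nabla h|+\rho_i^2|\Delta h|\le C$. We take $b_i:=e^h$.
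\end{proof}

We extend $b_i$ continuously by zero to $F_i\cap B_{1/2}(x_i)$ and put $\Pi_i:=(u_i,b_i)$.

\begin{lemma}\label{subm}
For large $i$, near each point of $U_i\setminus F_i$ there is a function $a$ such that $(\Pi_i,a)$ is a homeomorphism onto an open subset of $\R^n$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{subm}]
Suppose that this fails at points $z_i$, and blow up at $z_i$. Near the limit point $z$, a branch of $\theta\varphi$ is harmonic, hence a uniform limit of harmonic functions $a_i$. On a ball of fixed radius in the rescaled metric, the maps
$$\Phi_i:=\bigl(T_i(u_i-u_i(y_i))/r_i,\ b_i/r_i,\ a_i\bigr)$$
have uniformly bounded Laplacians and converge to $(\pr,\rho,\theta\varphi)$. The differential of this map at $z$ is an isometry, so Lemma \ref{chart} applies. Since $\Phi_i$ and $(\Pi_i,a_i)$ differ by an invertible affine map, we have a contradiction.
\end{proof}

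To finish the proof of Theorem \ref{edge}, let $W:=B_{1/8}(0)\subset\R^m$ and
$$Q_i:=\{z\in U_i:\ \Pi_i(z)\in W\times[0,\tau_i)\}.$$
This is an open neighborhood of $x_i$. Let $i$ be large. At a boundary point $z$ of $U_i$ we have either $\rho_i(z)=2\tau_i$, and then $b_i(z)>\tau_i$, or $\dd(z,x_i)=\frac14$ and $\rho_i(z)\le2\tau_i$, and then $|u_i(z)|>\frac18$. Hence $\Pi_i:Q_i\to W\times[0,\tau_i)$ is proper.

Over $W\times\{0\}$ this map is bijective, by (\ref{full}) and Lemma \ref{blow}. Over $W\times(0,\tau_i)$ it is a trivial bundle, by Lemmas \ref{subm} and \ref{sieb}. The fiber $\Gamma_i$ is a closed $1$-manifold. It is not empty, because $F_i$ consists of singular points and these have measure zero.

Extend a trivialization $W\times(0,\tau_i)\times\Gamma_i\to Q_i\setminus F_i$ by sending $\{(w,0)\}\times\Gamma_i$ to the unique point over $(w,0)$. The extension is continuous because $\Pi_i$ is proper. It induces a proper continuous bijection, and thus a homeomorphism, from the product of $W$ with the open cone over $\Gamma_i$ onto $Q_i$. The cone points correspond to $Q_i\cap F_i$. It remains to show that $\Gamma_i$ is connected for large $i$.

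Suppose not. Along a subsequence, choose $z_i,z_i'\in Q_i$ over $(0,\tau_i/2)$ in different components of $Q_i\setminus F_i$. Then $r_i:=\dd(z_i,x_i)\to0$. Apply Lemma \ref{blow} with this $r_i$ and with $y_i=x_i$. Any limit $z$ of the $z_i$ satisfies $\pr(z)=0$ and $\dd(z,o)=1$, hence $\rho(z)=1$. Thus $2r_i/\tau_i\to1$. The same argument gives $2\dd(z_i',x_i)/\tau_i\to1$. In the rescaled spaces, both sequences therefore subconverge to points of the circle $\{\pr=0,\rho=1\}$. Join $z_i$ to $z_i'$ by a chain of short geodesics which follows this circle. Along the chain $\tau_i/4<b_i<3\tau_i/4$, and the distance from $x_i$ is at most $\tau_i$. For large $i$ the chain lies in $Q_i\setminus F_i$, a contradiction.

So $\Gamma_i$ is a circle, and $(Q_i,Q_i\cap F_i)$ is homeomorphic to $(W\times\R^2,W\times\{0\})$.
\end{proof}

\subsection{Application to Noncollapsed Spaces. I}

For a pinched set $F$ we denote by $F'$ the closed set of those points of $F$ which are not flat points of $F$.

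\begin{lemma}\label{alt}
For $\theta,\eps\in(0,1)$ there is $\delta\in(0,1-\theta)$ such that the following holds. If $F$ is $(\theta,\delta)$-pinched, $x\in F'$ and $r\le1$, then there is a continuous map $u:F'\cap\bar B_r(x)\to\R^m$ of distortion at most $\eps r$ whose image contains no open ball of radius $\eps r$.
\end{lemma}

\begin{proof}
By rescaling we may assume $r=1$. Suppose that there are counterexamples $(X_i,F_i,x_i)$ with $\delta_i\to0$. By $(\ast)$ they subconverge to a cone $\R^l\times\Con(Z)$ with vertex set $\R^l$, where $l\le m$. The projection to $\R^l\subset\R^m$ is harmonic. Along a subsequence it is the uniform limit of harmonic maps $u_i:B_2(x_i)\to\R^l$. By $(\ast)$ the distortion of $u_i$ on $F_i\cap\bar B_1(x_i)$ tends to zero.

Since we are dealing with counterexamples, $u_i(F_i'\cap\bar B_1(x_i))$ contains a ball of radius $\eps$ in $\R^m$ for large $i$. Thus $l=m$, and the limit is $Y_\theta$. The center of this ball is $u_i(x_i')$ for some $x_i'\in F_i'\cap\bar B_1(x_i)$. Take $x_i'$ as the new base point, and multiply both the metric and $u_i-u_i(x_i')$ by $4/\eps$. All assumptions of Theorem \ref{edge} then hold. So $x_i'$ is a flat point of $F_i$ for large $i$, contrary to $x_i'\in F_i'$.
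\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Let $\eps=\eps(n-2,D(n))$ be given by Theorem \ref{holes}, and $\delta(\theta)$ by Lemma \ref{alt}. Countably many of the intervals $(\theta-\delta(\theta),\theta+\delta(\theta))$ cover $(0,1)$. For each of them, and for each integer $N\ge1$ such that $(X,N\dd)$ is $\nc(-\delta(\theta),n)$, consider in $(X,N\dd)$ the set
$$\{x:\ |\Theta(x,r)-\theta|\le\delta(\theta)\text{ for all }r\le1/\delta(\theta)\}.$$
It is closed, since $\Theta(\cdot,r)$ is continuous. These sets together make up the singular set. Intersecting them with countably many closed unit balls, we write the singular set as a countable union of compact sets $F$, each of which is $D(n)$-doubling and $(\theta,\delta(\theta))$-pinched after rescaling.

By Lemma \ref{alt} and Theorem \ref{holes}, each $F'$ has dimension at most $n-3$. By Lemma \ref{dim}(i), so does the union $\Sigma$ of the sets $F'$. Each $F\setminus F'$ is a locally flat $(n-2)$-dimensional submanifold of the manifold part. Points of density one are manifold points as well. Hence the closed set of non-manifold points is contained in $\Sigma$.
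\end{proof}

\section{Euclidean Factors of Tangent Cones}

\subsection{Metric Spaces with Thin Scales}

A point of $\widehat{\mathcal S}_k$ may lack symmetry only at very rare scales, and these scales depend on the point. The usual covering arguments for the Hausdorff dimension then break down. For the covering dimension, infinitely many thin scales are enough. The iteration below is modeled on Schmidt's construction of badly approximable numbers \cite{Sch}.

\begin{theorem}\label{limsup}
Let $A$ be $D$-doubling, let $\sigma=\sigma(k,C,D)$ be as in Lemma \ref{avoid}, and put $\kappa:=\sigma/12$. For $j\ge1$ let $P_j\subset A$ be $(k,C,\sigma)$-thin at scale $\kappa^j$. If every point of $A$ belongs to infinitely many $P_j$, then $\dim A\le k$.
\end{theorem}

\begin{proof}
We verify the criterion of Lemma \ref{dim}(ii). By a partition of unity, it is enough to approximate a bounded, locally Lipschitz map $f:A\to\R^{k+1}$. The sets
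$$A_j:=\{x\in A:\ |f(x)-f(y)|\le2^j\dd(x,y)\text{ for all }y\in A\}$$
increase to $A$. Fix $j_0\ge1$. For $j\ge j_0$ we choose recursively $4^j$-Lipschitz maps $h_j:A\to\R^{k+1}$ with $|h_j|\le(4\kappa)^j$ and
$$|f+h_{j_0}+\dots+h_j|\ge\sigma(4\kappa)^j\qquad\text{on }P_j\cap A_j.$$
Lemma \ref{avoid} allows this, because the Lipschitz constant of $f+h_{j_0}+\dots+h_{j-1}$ on $A_j$ is at most $2^j+4^j/3\le4^j$.

The map $g:=f+\sum_{j\ge j_0}h_j$ is continuous. Since $4\kappa=\sigma/3$, we have
$$\sum_{l>j}|h_l|\le\tfrac12\sigma(4\kappa)^j.$$
So $g$ has no zero on $P_j\cap A_j$ for any $j\ge j_0$, and these sets cover $A$. Finally, $|g-f|\le2(4\kappa)^{j_0}$, which tends to zero as $j_0\to\infty$.
\end{proof}

\subsection{Application to Noncollapsed Spaces. II}

\begin{proof}[Proof of Theorem \ref{main2}]
After rescaling, $K\ge-1$. By Lemma \ref{dim}(i) it suffices to treat the intersection $A$ of $\widehat{\mathcal S}_k$ with a closed unit ball. Take $\sigma$ and $\kappa$ from Theorem \ref{limsup}, with $C=9^k$ and $D=D(n)$. For $x\in A$ put
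$$E_j(x):=\{y\in B_{2\kappa^j}(x):\ \Theta(y)\le\Theta(x)\}.$$
Let $P_j$ be the set of those $x\in A$ for which, for all $t\in[\sigma,1]$, every $t\kappa^j$-separated subset of $E_j(x)$ has at most $9^kt^{-k}$ points.

The set $P_j$ is $(k,9^k,\sigma)$-thin at scale $\kappa^j$. Indeed, a $t\kappa^j$-separated subset of $P_j$ inside a ball of radius $\kappa^j$ is finite. If $x$ is an element of it with largest density, the whole subset lies in $E_j(x)$.

It remains to show that each $x\in A$ lies in infinitely many $P_j$. Let $Y=\lim(X,\dd/r_i,x)$ be a tangent cone which does not split off $\R^{k+1}$. Choose $j_i$ with $\kappa^{j_i+1}<r_i\le\kappa^{j_i}$. Cones are invariant under scaling, so $(X,\kappa^{-j_i}\dd,x)$ converges to $Y$ as well. By Lemma \ref{geo}(i) and (iv), every limit of points of $E_{j_i}(x)$ is a vertex of $Y$, and the vertices form a Euclidean space of dimension at most $k$.

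For large $i$, the rescaled set $E_{j_i}(x)$ therefore admits a map of distortion at most $\sigma/2$ into $\bar B_2(0)\subset\R^k$. For $t\in[\sigma,1]$ this map takes $t$-separated sets to $t/2$-separated sets, and these have at most $(1+8/t)^k\le9^kt^{-k}$ points. Hence $x\in P_{j_i}$ for all large $i$, and Theorem \ref{limsup} gives $\dim A\le k$.
\end{proof}

We finish with the consequences for the topology of tangent cones. They rely on the following result \cite[Theorems 1.4 and 1.6]{BPS}.

\begin{lemma}[Bru\`e/Pigati/Semola]\label{bps}
Let $X$ be a noncollapsed Ricci limit space of dimension $n\ge4$.
\begin{itemize}
\item[(i)] If $X=\R^{n-3}\times\Con(Z)$, then $Z$ is homeomorphic to $S^2$.
\item[(ii)] If every tangent cone at $x\in X$ has the form $\R^{n-4}\times\Con(Z)$, then all these spaces $Z$ are homeomorphic to each other.
\end{itemize}
\end{lemma}

\begin{corollary}[Topology of tangent cones]\label{cor}
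Let $X$ be a noncollapsed Ricci limit space of dimension $n\ge4$.
\begin{itemize}
\item[(i)] The points at which some tangent cone is not homeomorphic to $\R^n$ form a set of covering dimension at most $n-4$.
\item[(ii)] The points which have two non-homeomorphic tangent cones form a set of covering dimension at most $n-5$.
\end{itemize}
Both bounds are optimal.
\end{corollary}

\begin{proof}
Tangent cones of $X$ are again noncollapsed Ricci limit spaces. By Lemma \ref{bps}, the first set is contained in $\widehat{\mathcal S}_{n-4}$. The second is contained in $\widehat{\mathcal S}_{n-5}$, and is empty if $n=4$. The bounds now follow from Theorem \ref{main2}.

Equality in (i) holds for $\R^{n-4}\times\Con(\R P^3)$, the blow-down of the product of $\R^{n-4}$ with the Eguchi--Hanson space. Equality in (ii) holds for the product of $\R^{n-5}$ with the five-dimensional example of \cite{CN}, in which one point has tangent cones over both $S^4$ and $\mathbb CP^2\#\overline{\mathbb CP}{}^2$. The two product cones are distinguished by their local homology.
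\end{proof}

\begin{thebibliography}{99}

\bibitem{AH} L. Ambrosio, S. Honda, Local spectral convergence in $\RCD^*(K,N)$ spaces, Nonlinear Anal. 177 (2018).

\bibitem{BS} K. Bacher, K.-T. Sturm, Ricci bounds for Euclidean and spherical cones, arXiv:1003.2114.

\bibitem{BNS} E. Bru\`e, A. Naber, D. Semola, Boundary regularity and stability for spaces with Ricci bounded below, Invent. Math. 228 (2022).

\bibitem{BPS} E. Bru\`e, A. Pigati, D. Semola, Topological regularity and stability of noncollapsed spaces with Ricci curvature bounded below, arXiv:2405.03839.

\bibitem{CC} J. Cheeger, T. H. Colding, On the structure of spaces with Ricci curvature bounded below. I, J. Differential Geom. 46 (1997).

\bibitem{CJN} J. Cheeger, W. Jiang, A. Naber, Rectifiability of singular sets of noncollapsed limit spaces with Ricci curvature bounded below, Ann. of Math. 193 (2021).

\bibitem{ChN1} J. Cheeger, A. Naber, Lower bounds on Ricci curvature and quantitative behavior of singular sets, Invent. Math. 191 (2013).

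\bibitem{ChN2} J. Cheeger, A. Naber, Regularity of Einstein manifolds and the codimension 4 conjecture, Ann. of Math. 182 (2015).

\bibitem{CN} T. H. Colding, A. Naber, Characterization of tangent cones of noncollapsed limits with lower Ricci bounds and applications, Geom. Funct. Anal. 23 (2013).

\bibitem{Mix} Counterexamples to Naber's conjecture on dimension estimates for sets of mixed tangent cones, preprint (2026), arXiv:2612.10589.

\bibitem{DG1} G. De Philippis, N. Gigli, From volume cone to metric cone in the nonsmooth setting, Geom. Funct. Anal. 26 (2016).

\bibitem{DG2} G. De Philippis, N. Gigli, Non-collapsed spaces with Ricci curvature bounded from below, J. \'Ec. polytech. Math. 5 (2018).

\bibitem{FF} H. Federer, W. H. Fleming, Normal and integral currents, Ann. of Math. 72 (1960).

\bibitem{HP} S. Honda, Y. Peng, A note on the topological stability theorem from RCD spaces to Riemannian manifolds, Manuscripta Math. 172 (2023).

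\bibitem{HW} W. Hurewicz, H. Wallman, Dimension Theory, Princeton University Press, 1941.

\bibitem{Ji} R. Jiang, Cheeger-harmonic functions in metric measure spaces revisited, J. Funct. Anal. 266 (2014).

\bibitem{KM} V. Kapovitch, A. Mondino, On the topology and the boundary of $N$-dimensional $\RCD(K,N)$ spaces, Geom. Topol. 25 (2021).

\bibitem{Ke} C. Ketterer, Cones over metric measure spaces and the maximal diameter theorem, J. Math. Pures Appl. 103 (2015).

\bibitem{LN} N. Li, A. Naber, Quantitative estimates on the singular sets of Alexandrov spaces, Peking Math. J. 3 (2020).

\bibitem{LLNR} Y. Liokumovich, B. Lishak, A. Nabutovsky, R. Rotman, Filling metric spaces, Duke Math. J. 171 (2022).

\bibitem{LV} J. Lott, C. Villani, Ricci curvature for metric-measure spaces via optimal transport, Ann. of Math. 169 (2009).

\bibitem{Me} X. Menguy, Noncollapsing examples with positive Ricci curvature and infinite topological type, Geom. Funct. Anal. 10 (2000).

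\bibitem{MN} A. Mondino, A. Naber, Structure theory of metric measure spaces with lower Ricci curvature bounds, J. Eur. Math. Soc. 21 (2019).

\bibitem{Na} A. Naber, Conjectures and open questions on the structure and regularity of spaces with lower Ricci curvature bounds, SIGMA 16 (2020).

\bibitem{Sch} W. M. Schmidt, On badly approximable numbers and certain games, Trans. Amer. Math. Soc. 123 (1966).

\bibitem{Si} L. C. Siebenmann, Deformation of homeomorphisms on stratified sets, Comment. Math. Helv. 47 (1972).

\bibitem{ST} M. Simon, P. M. Topping, Local mollification of Riemannian metrics using Ricci flow, and Ricci limit spaces, Geom. Topol. 25 (2021).

\bibitem{St} K.-T. Sturm, On the geometry of metric measure spaces. I, II, Acta Math. 196 (2006).

\end{thebibliography}

\end{document}
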